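# The cubic Schrödinger equation on the square torus at the critical scaling: a kinetic limit with Talbot echoes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cubic NLS equation on the square torus of dimension $d\ge3$, with Gaussian data at the endpoint scaling law of wave turbulence. We prove that the two-time correlations of the Fourier modes converge to the solution of a closed system with delays at all rational times. The convergence holds on the whole lifespan of that solution. The limiting energy spectrum does not, in general, obey the wave kinetic equation.

## 1. Introduction and results

Consider the cubic NLS equation with random data on a torus of period $L$, with a nonlinearity of strength $L^{-\gamma}$. The wave kinetic equation (WKE) has been derived for $\gamma<1$, and for $\gamma=1$ if the torus is generic [DH1, DH2, DH3]. This paper treats the endpoint $\gamma=1$ on the square torus. There the linear flow refocuses at rational times (the Talbot effect), and the limiting equation keeps a memory of these times.

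We first state the theorem and compare it with earlier work. Section 2 outlines the proof, which occupies Sections 3–6. Three auxiliary statements are proved in Section 7.

### 1.1. The setting

Let $d\ge3$, $e(\theta)=e^{2\pi i\theta}$ and $\Lambda=L^{d-1}$, where $L$ is large. On $\mathbb R^d/\mathbb Z^d$ consider
$$
i\partial_tu+\tfrac1{4\pi}\nabla^2u\pm|u|^2u=0,\qquad u(0,X)=\Lambda^{-1/2}\sum_{k\in\mathbb Z^d}\sqrt{n_0(k/L)}\,g_k\,e(k\cdot X). \tag{1.1}
$$
Here $0\le n_0\in C_c^\infty(\mathbb R^d)$, and the $g_k$ are independent complex Gaussians with $\mathbb E|g_k|^2=1$.

The function $L^{-1/2}u(t/L^2,X/L)$ solves the equation of period $L$ with nonlinearity of strength $L^{-1}$. So times of order one in (1.1) are kinetic times for $\gamma=1$. The data are also normalised in $H^{-1/2}$, the critical space of the probabilistic scaling [DNY].

Write
$$u=\Lambda^{-1/2}e^{\pm2it\|u\|_{L^2}^2}\sum_k a_k(t)\,e(k\cdot X-t|k|^2/2).$$
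Since the mass is conserved, (1.1) becomes $\dot a=\pm i\mathcal N_t(a,a,a)$, where
$$
\mathcal N_t(a,b,c)_k=\Lambda^{-1}\sum_{x,y\in\mathbb Z^d}\varsigma(x,y)\,e(t\,x\cdot y)\,a_{k+x}b_{k+y}\bar c_{k+x+y},\qquad \varsigma=1-\mathbb 1_{x=0}-\mathbb 1_{y=0}. \tag{1.2}
$$
The sign does not affect the limit or the estimates, and we take it to be $+$.

### 1.2. The result

For functions of $s\in\mathbb R^d$ put
$$
\mathcal R_\beta(f_1,f_2,f_3)(s)=\iint e(\beta x\cdot y)f_1(s+x)f_2(s+y)f_3(s+x+y)\,dx\,dy,
$$
and let $\mathcal R=\int_{\mathbb R}\mathcal R_\beta\,d\beta$ and $\mathcal R^+=\int_0^\infty\mathcal R_\beta\,d\beta$. Thus $\mathcal R$ is integration against $\delta(x\cdot y)$.

The unknowns are a correlation $F(t,t';s)$ and a response $G(t,r;s)$, $r\le t$. For a trilinear operator $\mathcal A$ set
$$
D[\mathcal A]=2\mathcal A(F,F,\bar F),\qquad \Sigma[\mathcal A]=2\mathcal A(F,F,\bar G)-2\mathcal A(G,F,\bar F)-2\mathcal A(F,G,\bar F),
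$$
with all functions taken at the same pair of times. Let $q_\theta$ be the denominator of $\theta\in\mathbb Q$. The limiting system is
$$
G(t,r)=1+\int_r^t\Sigma[\mathcal R^+](\tau,\tau)G(\tau,r)\,d\tau+\sum_{0<\theta<t-r}q_\theta^{-d}\int_{r+\theta}^t\Sigma[\mathcal R](\tau,\tau-\theta)G(\tau-\theta,r)\,d\tau, \tag{1.3}
$$
$$
F(t,t')=n_0G(t,0)\bar G(t',0)+\sum_{\theta}q_\theta^{-d}\int G(t,\tau)D[\mathcal R](\tau,\tau-\theta)\bar G(t',\tau-\theta)\,d\tau. \tag{1.4}
$$
The sums run over rationals. The last integral is over $0\le\tau\le t$, $0\le\tau-\theta\le t'$.

Fix a smooth, compactly supported partition of unity $\chi_Q=\chi(\cdot-Q)$, $Q\in\mathbb Z^d$, and put
$$
\|f\|_Q=\int(1+|\lambda|)^{2d+1}|\widehat{\chi_Qf}(\lambda)|\,d\lambda,\qquad 
\|G\|_T=\sup_Q\sup_{\text{times}\le T}\|G\|_Q,\qquad \|F\|_T=\sum_Q\sup_{\text{times}\le T}\|F\|_Q .
$$
A solution on $[0,T]$ is a pair with finite norms, continuous in time, with $F(t',t)=\overline{F(t,t')}$. It is unique, and it exists for small $T$ (Section 7.3). Let $T_*\in(0,\infty]$ be its lifespan.

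**Theorem 1.1.** *Let $d\ge3$ and $T<T_*$. For large $L$ there is an event $\Omega_L$ of probability at least $1-L^{-2}$ on which (1.1) has a smooth solution on $[0,T]$, and*
$$
\lim_{L\to\infty}\ \sup_{k\in\mathbb Z^d}\ \sup_{t,t'\in[0,T]}\Big|\mathbb E\big(\mathbb 1_{\Omega_L}a_k(t)\bar a_k(t')\big)-F(t,t';k/L)\Big|=0 .
$$

No smallness of $n_0$ or $T$ is assumed.

### 1.3. The energy spectrum

Let $n(t)=F(t,t)$. Differentiating (1.4) on the diagonal and using (1.3), we find for almost every $t$
$$
\dot n=2\mathcal K(n)+2\operatorname{Re}\sum_{0<\theta<t}q_\theta^{-d}\big(\Sigma[\mathcal R]\bar F+D[\mathcal R]\bar G\big)(t,t-\theta). \tag{1.5}
$$
Here $\mathcal K(n)=\mathcal R(n,n,n)+n\mathcal R(n,n,1)-2n\mathcal R(1,n,n)$ is the wave kinetic integral. Without the sum, (1.5) is the WKE.

As $t\to0$, the last term of (1.5) equals $(4\mathcal K(n_0)+o(1))\sum_{0<\theta<t}q_\theta^{-d}$, and $\sum_{0<\theta<t}q_\theta^{-d}\asymp t^{d-1}$. So if $\mathcal K(n_0)\ne0$, the WKE fails on every initial time interval. In particular, the genericity assumption in [DH1] cannot be dropped.

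### 1.4. Discussion of the result

On the square torus, [DH2, DH3] require $\gamma<1$. The works [CG, DH0] stop a small power of $L$ before the kinetic time. Deng, Nahmod and Yue [DNY, §1.1.2] treat data of the form (1.1) above the critical regularity. They show that the motion is linear up to a phase almost until a threshold time, and ask whether an effective equation holds at the threshold. Theorem 1.1 gives this equation in the critical case. To our knowledge, no limit had been identified there.

De Suzzoni [dS] found arithmetic discontinuities in time for a quintic equation in a finite box. Effective equations driven by exact resonances appear in [DKMV] for truncated solutions of a stochastic model, and in [Za] for a quintic system. The algebraic form of (1.3)–(1.4) is that of Kraichnan's direct interaction closure [Kr, DELRV].

Our starting point is the method of Dymov and Kuksin [DK]. They run one cycle through a Feynman diagram and use the momentum jumps $z_v$ along it as coordinates. The resonance functions then become $z_v\cdot(\alpha z)_v$, where $\alpha$ is a skew-symmetric incidence matrix (compare [Bo]). We use these coordinates for diagrams with about $\log L$ vertices, and the skew-symmetry controls the degenerate vertices.

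Several other ideas are borrowed. Counting momenta vertex by vertex goes back to [LS]. The role of ladders and chains, the cancellation in chains, and the approximate inverse of the linearised equation come from [DH1, DH2]. Skeleton expansions and conformal re-expansion of series are classical.

We do not treat $d=2$, and we do not decide whether $T_*=\infty$.

**Notation.** Constants $C,c>0$ may depend on $d,n_0,T$, but not on $L$ or on the size of a diagram. A *box* is a cube of side $CL$ placed anywhere. We write $\langle\sigma\rangle=1+|\sigma|$, and $\|\beta\|_{\mathbb T}$ is the distance from $\beta$ to $\mathbb Z$.

## 2. Preliminaries and outline of the proof

### 2.1. Exponential sums and lattice points

Put
$$
\mathcal P(\beta)=L(1+L\|\beta\|_{\mathbb T})^{-2},\qquad \omega(\theta)=L^{-1}\#\{l\in\mathbb Z:|l|\le L,\ \|\theta l\|_{\mathbb T}\le1/L\}.
$$
Then $L^{-1}\le\omega\le3$. If $f$ is supported in a cube of bounded side, summation by parts gives
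$$
\Big|\sum_kf(k/L)e(\beta\cdot k)\Big|\le C\|f\|_{C^{2d}}\prod_{a=1}^d\mathcal P(\beta^a). \tag{2.1}
$$
Let $\varphi,\varphi'$ be smooth cutoffs adapted to boxes. Let $|\mathsf c(x,y)|\le1$, with $\mathsf c=1$ unless $x$ or $y$ belongs to a given two-point set. Consider
$$
W=\sum_{x,y}\varphi(x)\varphi'(y)\mathsf c(x,y)\,e(\theta x\cdot y+\lambda\cdot x+\lambda'\cdot y).
$$

**Lemma 2.1.** *(a) If $\omega(\theta)\ge\epsilon>10/L$, then $\theta$ lies within $C/(\epsilon L^2)$ of a rational with denominator at most $C/\epsilon$. The set $\{\omega\ge\epsilon\}\cap[0,1]$ has measure at most $C(\epsilon L)^{-2}$. Hence $\int_0^1\omega^p\le C_pL^{-2}$ for $p>2$.*

*(b) $|W|\le CL^{2d}\omega(\theta)^d$, uniformly in $\lambda,\lambda'$ and the boxes.*

*(c) Let $W(\Delta)$ be the part of $W$ with $x=\Delta$, or alternatively the part with $x+y=\Delta$. Then $\sum_\Delta|W(\Delta)|^2\le CL^{3d}\omega(\theta)^d$.*

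Set $\eta=L^{-1/(2d)}$ and $A=C\Lambda$. Call $x\in\mathbb Z^d$ *small* if $x=0$ or $|x|_\infty/\gcd(x)\le\eta^{-1}$. Put $\kappa(x)=1$ for small $x$, and $\kappa(x)=L^{-2}$ otherwise.

**Lemma 2.2.** *Let all integer vectors range over boxes.*

*(a) A hyperplane $x\cdot y=m$ with $x\ne0$ contains at most $A$ points $y$, and at most $\eta A$ if $x$ is not small. A sphere contains at most $\eta A$ points.*

*(b) $\sum_x\kappa(x)\le\eta A$.*

*(c) At most $A^2$ pairs satisfy $x\cdot y=m$.*

### 2.2. A deformation of the equation

The power series in the coupling need not converge at time $T$. We therefore use a coupling that acts on a growing time interval:
$$
\varrho(t,\mu)=\frac{\mu}{\mu+(1-\mu)e^{\Gamma_0t}} .
$$
We have $\varrho(t,0)=0$ and $\varrho(t,1)=1$. For $\mu\in[0,1]$, the function $\varrho(\cdot,\mu)$ is within $2/\Gamma_0$ in $L^1(0,T)$ of the indicator of an initial interval.

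Let $\mathcal U$ be a thin convex neighbourhood of $[0,1]$ in $\mathbb C$, symmetric about $\mathbb R$. Let $\Psi$ map the unit disc $\mathbb D$ conformally onto $\mathcal U$, with $\Psi(0)=0$ and $\Psi'(0)>0$. Put
$$\zeta_0=\Psi^{-1}(1)\in(0,1),\qquad \psi(t,\zeta)=\varrho(t,\Psi(\zeta)).$$
For thin $\mathcal U$ we have $|\psi|\le2$. The Taylor coefficients of $\psi$ in $\zeta$ are real, and $\psi(t,\zeta_0)=1$.

Let $\sum\zeta^na_n(t)$ be the formal solution of $\dot a=i\psi\mathcal N_t(a,a,a)$ with the data (1.1). Conjugation acts on the coefficients only. Let $\sum\zeta^nJ_n(t,r)$ be the formal solution of
$$
\partial_tJ=i\psi\mathcal B_t(a)J,\quad J(r,r)=\mathrm{Id},\qquad \mathcal B_t(a)h=\mathcal N_t(h,a,a)+\mathcal N_t(a,h,a)+\mathcal N_t(a,a,h).
$$
We write $(Jh)_k=\sum_{k'}(J^+_{kk'}h_{k'}+J^-_{kk'}\bar h_{k'})$.

**Theorem 2.3.** *One can choose $\Gamma_0$ and $\mathcal U$, depending only on $d,n_0,T$, so that the following holds. Fix $K>0$ and let $M=\lceil K\log L\rceil$. For large $L$, all $n\le M$, all $k,k'$ and all times in $[0,T]$,*
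$$
\mathbb E|a_{n,k}(t)|^4\le L,\qquad \mathbb E|J^\pm_{n,kk'}(t,r)|^2\le L .
$$
*If $\zeta_0^M\le L^{-2}$, then $b=\sum_{n\le M}\zeta_0^na_n$ satisfies $\mathbb E\,b_k(t)\bar b_k(t')-F(t,t';k/L)\to0$ uniformly.*

### 2.3. Outline of the proof

*Step 1.* We expand the moments in Feynman diagrams and sum all insertions of triple edges. These sums solve a finite-$L$ version of (1.3)–(1.4). What remains is a sum over skeletons. Shortening the long ladders and chains of a skeleton produces its core.

*Step 2.* In the coordinates of [DK], we show that the number of resonant momenta of a core gains a power of $L$ per vertex.

*Step 3.* The time integration at a core vertex loses logarithms, which this gain absorbs. Ladders and chains have no such gain. We estimate them without loss by summing over momenta first. This proves Theorem 2.3.

*Step 4.* We correct $b$ to an exact solution.

## 3. Feynman diagrams and formula for the expectations

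### 3.1. Diagrams

Consider three formal series, in which each factor has its own variable $\zeta_i$:
$$
\text{(I) }\ \mathbb E\,a_k(t)\bar a_k(t'),\qquad \text{(II) }\ \mathbb E\,(a_k\bar a_ka_k\bar a_k)(t),\qquad \text{(III) }\ \mathbb E\,(J^\pm_{kk'}\bar J^\pm_{kk'})(t,r).
$$
Duhamel's formula expands each factor in ternary trees. In (III) one leaf of each tree, the *source*, has momentum $k'$ and time $r$. By Wick's theorem the other leaves are glued in pairs, forming *Wick edges*. The remaining edges, *tree edges*, join a child to its parent.

Direct an edge towards the root if it carries an unconjugated variable, and away from the root otherwise. Glue the roots in conjugate pairs, and in (III) glue the two sources. The one or two gluing points are called *marks*. They subdivide edges, and each side of a mark keeps its time. Every connected component contains a root mark.

Each vertex has two entering and two leaving *ports*. The port leading to its parent is its *pointer*. We number the ports in both groups. The pointer may receive either number in its group, which we compensate by a factor $1/2$.

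If one entering momentum is $p$ and the leaving momenta are $p+x,p+y$, we call $x,y$ the *transfers* of the vertex. They are defined up to order and a common sign. Put
$$
m_v=\tfrac12\Big(\sum_{\rm leaving}|k_e|^2-\sum_{\rm entering}|k_e|^2\Big)=-x\cdot y .
$$
The value of a diagram is a sum over conserved momenta and an integral over vertex times in $[0,T]$. A vertex contributes
$$
\pm\frac{i}{2\Lambda}\,\psi(t_v,\zeta_i)\,\varsigma(x,y)\,e(t_vm_v), \tag{3.1}
$$
with the sign $+$ exactly when its pointer is a leaving port. A Wick edge contributes $n_0(k_e/L)$. A tree edge contributes the indicator that the child's time does not exceed the parent's.

### 3.2. Skeletons

If two vertices are joined by three unmarked edges, delete them and join the two remaining edges. Repeat as long as possible. Distinct triple edges have no common vertex, so the result does not depend on the order. We call it the *skeleton*.

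The diagrams with a given skeleton arise, once each, by replacing its edges with *lines*. A line is a string of blocks, and a block consists of two vertices joined by three lines.

The pointers lead to the roots and form no cycle. So in a block either both vertices point outwards, or one points outwards and the other points to it through one of the three lines. A tree edge is replaced by a string of blocks of the second kind, all pointing to the parent. A Wick edge is replaced by two such strings, which point away from a central Wick edge or a central block of the first kind.

A block has eight port numberings. By (3.1), the blocks of the two kinds therefore give $D[\mathcal Q_\theta]$ and $\Sigma[\mathcal Q_\theta]$. Here $\theta$ is the difference of the two times, and
$$
\mathcal Q_\theta(f_1,f_2,f_3)(s)=\Lambda^{-2}\sum_{x,y}\varsigma(x,y)^2e(\theta x\cdot y)f_1(s+\tfrac xL)f_2(s+\tfrac yL)f_3(s+\tfrac{x+y}L).
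$$
Thus, for couplings $\rho,\rho'$ among the $\psi(\cd,\zeta_i)$, the sums over lines are the formal solutions of
$$
G^\rho(t,r)=1+\iint_{r\le\tau'\le\tau\le t}\rho(\tau)\rho(\tau')\,\Sigma[\mathcal Q_{\tau-\tau'}](\tau,\tau')\,G^\rho(\tau',r)\,d\tau'd\tau, \tag{3.2}
$$
$$
F^{\rho\rho'}(t,t')=n_0G^\rho(t,0)\bar G^{\rho'}(t',0)+\int_0^t\!\!\int_0^{t'}\rho(\tau)\rho'(\tau')\,G^\rho(t,\tau)D[\mathcal Q_{\tau-\tau'}](\tau,\tau')\bar G^{\rho'}(t',\tau')\,d\tau'd\tau. \tag{3.3}
$$
In $\Sigma$ we use $F^{\rho\rho}$ and $G^\rho$, and in $D$ we use $F^{\rho\rho'}$. For complex couplings, $\bar F^{\rho\rho'}(t,t')$ means $F^{\rho'\rho}(t',t)$. The function $\bar G^\rho$ is a further unknown. It solves (3.2) with $G,F,\mathcal Q_\theta$ exchanged with $\bar G,\bar F,\mathcal Q_{-\theta}$.

Consequently (I)–(III) are sums over skeletons with *dressed* edges. A Wick edge directed from time $r$ to time $t$ contributes $F(t,r)$. A tree edge with parent time $t$ and child time $r$ contributes $\mathbb 1_{r\le t}G(t,r)$ if it is directed to the parent, and $\mathbb 1_{r\le t}\bar G(t,r)$ otherwise.

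**Proposition 3.1.** *For suitable $\Gamma_0,\mathcal U$ and large $L$, the system (3.2)–(3.3) has a solution on $[0,T]$, holomorphic in the variables $\zeta_i\in\mathbb D$. There are numbers $\phi(Q)$, with $\sum_Q\phi(Q)$ bounded uniformly in $L$ and the $\zeta_i$, such that:*

*(i) In $\|\cdot\|_Q$, the functions $G^\rho,\bar G^\rho$ and their first time derivatives are bounded by $C$. The functions $F^{\rho\rho'}$ and their first time derivatives are bounded by $\phi(Q)$.*

*(ii) For fixed $s\in\operatorname{supp}\chi_Q$, each function in (3.2)–(3.3) is an integral of products $\varphi(t)\varphi'(t')$, with $\varphi,\varphi'$ of BV norm at most $1$. The total mass is at most $C$ for $G,\bar G$ and at most $\phi(Q)$ for $F$.*

*(iii) If all $\zeta_i=\zeta_0$, then $F^{\rho\rho'}\to F$ uniformly as $L\to\infty$.*

### 3.3. Ladders, chains and cores

The definitions below concern vertices of a skeleton that have no marked edge.

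A *rung* is a pair of vertices joined by a double edge, each of which has two further distinct neighbours. Two rungs are *consecutive* if their vertices are matched by two edges of opposite directions, called *rails*. A *ladder* is a maximal sequence of consecutive rungs.

A *link* is a vertex joined to each of two distinct vertices by a pair of oppositely directed edges. A *chain* is a maximal sequence of links, each the parent of the next.

A vertex belongs to at most one rung, and a rung is consecutive to at most two others. A closed ladder would be a component without a mark. So ladders and chains are pairwise disjoint open sequences.

Suppose the left rail entering a rung at $v$ carries $p$, and the left rail leaving it at $v'$ carries $p+\xi$. By conservation, the right rails carry $p+\Delta$ (leaving) and $p+\Delta+\xi$ (entering), for some $\Delta$. Let $p+x,p+y$ be the momenta leaving $v$, so that $m_v=-x\cdot y$. According as the double edge has opposite or equal directions,
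$$
\Delta=x,\quad m_{v'}=x\cdot(y-\xi),\qquad\text{or}\qquad \Delta=x+y-\xi,\quad m_{v'}=(x-\xi)\cdot(y-\xi). \tag{3.4}
$$
The two factors in $m_{v'}$ are, up to signs, the transfers of $v'$.

The *core* of a skeleton is formed by two operations.

- In each ladder with at least $8$ rungs, keep the first two and the last two, and remove the others. Rejoin the rails according to their directions. Along the two new edges the momentum has prescribed *jumps* $\Delta$ and $-\Delta$, where $\Delta$ is the total shift across the removed rungs.
- In each chain with at least $4d+3$ links, keep the first and the last, and contract the others to one *merged* vertex. Its transfer $x$ is the momentum difference on any double edge of the chain.

Two adjacent links cannot point to each other, so a sequence of adjacent links consists of at most two chains. The core therefore has these properties.

**(C1)** Every triple edge contains a mark.

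**(C2)** Sequences of consecutive rungs, and sequences of adjacent links, have bounded length.

**(C3)** An edge with a jump is not a loop, is not multiple, and lies in no triangle. A merged vertex has no loop.

## 4. Change of coordinates and counting of momenta

Take a connected component of a core with $N\ge1$ vertices, and an edge $\mathfrak e$ carrying a root mark. Fix the momentum on $\mathfrak e$, the jumps, the integers $m_v$, and a box for the momentum at each port.

An assignment of conserved momenta with these data is *admissible* if two conditions hold. At an ordinary vertex, the transfers are both zero or both non-zero. At a merged vertex, $x=0$ implies $y=0$. The *weight* of the assignment is the product of $\kappa(x)$ over the merged vertices.

**Theorem 4.1.** *The total weight of admissible assignments is at most $(C\Lambda)^NL^{-c\max(N-C,0)}$. In case (I) it is at most $(C\Lambda)^NL^{-cN}$.*

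### 4.1. The cycle and the incidence matrix

Choose an Euler circuit starting along $\mathfrak e$. It passes each vertex $v$ twice. The momentum changes by some $z_v$ at the first passage and, by conservation, by $-z_v$ at the second. The vectors $z_v$ are free coordinates on the conserved assignments.

Put $\alpha_{vv'}=1$ if only the first passage of $v'$ lies between the passages of $v$. Put $\alpha_{vv'}=-1$ if only the second does, and $\alpha_{vv'}=0$ otherwise. The matrix $\alpha$ is skew-symmetric.

Summing the changes between the two passages of $v$ shows that the transfers of $v$ are $z_v$ and
$$
w_v=(\alpha z)_v+\text{const},\qquad m_v=-z_v\cdot w_v . \tag{4.1}
$$
The constant comes from the jumps. This is the change of coordinates of [DK, §5]. All momenta are affine functions of $z$ with scalar coefficients. When taking spans, we identify them with their linear parts, which are forms on $\mathbb R^N$.

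We split the assignments into at most $4^N$ classes by sorting the vertices.

- A vertex is *generic* if it is ordinary and neither transfer is small.
- It is *diagonal* if $z_v=w_v=0$. We then put $f_v=z_v$.
- Otherwise it is *special*, and we choose a non-zero $f_v\in\{z_v,w_v\}$. We take a small transfer if $v$ is ordinary, and the transfer $\pm x$ if $v$ is merged.

A vertex with a loop has a zero transfer, so it is diagonal. Every non-generic vertex may be given the weight $\kappa(f_v)$. Let $S$ be the set of non-generic vertices, and let $V_0$ be the span of their forms $f_v$.

**Lemma 4.2.** *The space $V_0$ and the forms $z_v,w_v$ of all generic vertices together span a space of codimension at least $|S|-\dim V_0$.*

*Proof.* Split $S=S_z\cup S_w$ according as $f_v=z_v$ or $f_v=w_v$. A relation $\sum_{v\in S}c_vf_v=0$ reads $c^z+\alpha^{\mathsf T}c^w=0$, where $c^z,c^w$ are the parts of $c$ on $S_z,S_w$. By skew-symmetry, $c^z=\alpha c^w$.

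At the point $z=c^w\in\mathbb R^N$, the form $z_v$ therefore vanishes for $v\notin S_w$, and $w_v$ vanishes for $v\notin S_z$. So all the listed forms vanish there. The map $c\mapsto c^w$ is injective on the space of relations, which has dimension $|S|-\dim V_0$. ∎

### 4.2. Exploration of the core

Delete $\mathfrak e$, then delete all bridges. Isolated vertices are always discarded. The remaining components, called *pieces*, are bridgeless, and each has a vertex of degree $2$ or $3$.

A *step* selects a vertex, deletes its edges, and then deletes all bridges. We select a generic vertex of degree $2$ if there is one. Otherwise we select any vertex of degree $2$, and failing that one of degree $3$. We continue until no edge is left. A port becomes *free* when its edge is deleted.

Step $i$ acts on one piece and lowers the cycle rank by $\delta_i=\deg v-1$. Contract the new pieces to points. The deleted edges then form a cycle if $\delta_i=1$, and a subdivided triple edge if $\delta_i=2$. Hence each new piece receives at most three free ports. This also holds for the initial deletion.

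Let $\varkappa_i$ be the number of vertices discarded in step $i$. If $\delta_i=1$, they all have degree $2$. If $\delta_i=2$, no vertex of degree $2$ is present, so $\varkappa_i\le2$. Moreover,
$$
\sum_i\delta_i=\sum_i\varkappa_i=N. \tag{4.2}
$$

Call a step *regular* if it leaves exactly one new piece and $\varkappa_i=\delta_i$. There are two kinds. A *link step* discards one vertex. A *rung step* discards two vertices joined by a double edge. In either case the discarded vertices have two free ports, the *inputs*, and the step creates two free ports on the new piece, the *outputs*.

A rung step is *level* if its inputs have opposite directions and equal momenta. We split the assignments into at most $2^N$ further classes according to which rung steps are level.

Let $V$ be the span of $V_0$ and of the input differences of all level steps. Let $E_i$ be the span of the momenta on the edges deleted before step $i$. The annihilator of $E_i$ is the cycle space of the remaining graph. If $v$ is the selected vertex, then $E_{i+1}=E_i+\operatorname{span}(z_v,w_v)$ and $\dim E_{i+1}-\dim E_i=\delta_i$. Put
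$$
\delta_i'=\dim(E_{i+1}+V)-\dim(E_i+V)\le\delta_i,\qquad\text{so that}\quad \dim V+\sum_i\delta_i'=N .
$$

### 4.3. Proof of Theorem 4.1

*The count.* First choose the values of a basis of $V$ taken from its generators. By Lemma 2.2(b), each costs at most $\eta A$, weights included. Then choose $z_v,w_v$ for the selected vertices in order.

Step $i$ costs at most $A^{\delta_i'}$. For $\delta_i'=2$ this is Lemma 2.2(c). For $\delta_i'=1$, a non-trivial combination of $z_v,w_v$ is already known; it is $f_v$ if $v$ is not generic. Then (4.1) leaves a hyperplane or a sphere, and Lemma 2.2(a) applies. This cost improves to $\eta A$ at a generic vertex, and to $1$ at a diagonal one.

A non-level rung step with $\delta_i'=2$ costs only $\eta A^2$. Indeed, its selected vertex is generic. If the inputs have opposite directions, then $\xi\ne0$ in (3.4), and the value of $m_v+m_{v'}$ confines $x$ or $x+y$ to a hyperplane. If they have the same direction, the double edge has opposite directions. In that case $m_v+m_{v'}=\pm x\cdot(x+\xi)$ with a known $\xi$, which confines $x$ to a sphere. So one combination has at most $A$ values, and the other then has at most $\eta A$.

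Call a step *good* if $\delta_i'=\delta_i$ and it is either a non-level rung step, or a step with $\delta_i=1$ at a generic or diagonal vertex. Let $j$ be $\dim V$ plus the number of good steps. The class has weight at most $A^N\eta^j$. It remains to prove that $N\le C(j+1)$, and that $j\ge1$ in case (I).

*Irregular steps.* At most $\dim V$ steps have $\delta_i'<\delta_i$. So at most $j$ steps are good or have $\delta_i'<\delta_i$.

The forms of the selected vertices span the whole space. Modulo the space of Lemma 4.2, a selected non-generic vertex adds at most one dimension. Hence at most $\dim V_0\le j$ non-generic vertices are never selected.

When a piece is created, at most three of its vertices acquire degree $2$. If one of them is generic, then the step acting on that piece selects a generic vertex of degree $2$. So at most $3j$ generic vertices ever have degree $2$. We conclude that
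$$\sum_{\delta_i=1}(\varkappa_i-1)\le4j.$$
By (4.2), at most $4j$ steps have $\delta_i=2$ and $\varkappa_i=1$.

Now consider a *terminal* step, one that leaves no new piece. If $\delta_i=2$, the piece is a triple edge not containing $\mathfrak e$. By (C1) this happens at most once, and never in case (I). If $\delta_i=1$, the piece is a cycle. Then either the selected vertex is generic or diagonal, or the cycle contains a non-generic vertex that is never selected.

So there are at most $2j+1$ terminal steps, and at most $2j$ in case (I). At least one step is terminal, so $j\ge1$ in case (I).

Every piece is acted on exactly once. Hence the number of steps leaving two or more pieces is at most the number of terminal steps. Altogether, at most $C(j+1)$ steps are not regular.

*Neutral steps.* Call a regular step *neutral* if $\delta_i'=\delta_i$ and it is not good. All but $C(j+1)$ steps are neutral. A neutral step is a level rung step, or a link step at a special vertex.

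In the second case, both the input difference and $f_v$ belong to $E_i+V$. Since $\delta_i'=1$, they are the same combination of $z_v,w_v$ up to sign. So the inputs have opposite directions, and their difference is $\pm f_v\ne0$. In both cases the input difference belongs to $V$.

The initial deletion and the non-neutral steps create as many pieces as there are non-neutral steps. So they create at most $C(j+1)$ free ports.

Suppose both inputs of a neutral step are outputs of neutral steps. We claim that they are outputs of the same step. Otherwise, let the later one be created in step $i$. Its momentum lies in $E_{i+1}\setminus E_i$. It also lies in $E_i+V$, because the other input lies in $E_i$ and their difference lies in $V$. This contradicts $\delta_i'=\delta_i$.

The neutral steps thus form at most $C(j+1)$ sequences, in which the outputs of each step are the inputs of the next. A sequence cannot contain both kinds of step. At a change of kind, the two connecting edges lie in a triangle and have no jumps, by (C3). The momentum difference would then be both zero and non-zero.

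So, apart from its ends and the marked edges, each sequence consists of consecutive rungs or of adjacent links. By (C2) it has bounded length. There are therefore at most $C(j+1)$ steps, and (4.2) gives $N\le C(j+1)$. ∎

## 5. Main estimate

We insert $\sum_Q\chi_Q(k_e/L)=1$ on every edge of a skeleton, except the edges inside merged parts. We call $Q$ the *cube* of the edge.

### 5.1. Ladders

Consider the $\ell\ge4$ removed rungs of a ladder. Fix their times, all cubes, and the momenta on the four connecting rails. Let $\mathcal L$ be the sum over the inner momenta of the product of the vertex factors and the inner dressed edges.

**Lemma 5.1.** *The quantity $|\mathcal L|$ has a majorant, independent of the four outer momenta, whose integral over the $2\ell$ times is at most*
$$
\frac{C^\ell L^{-d}}{\lfloor\ell/2\rfloor!}\prod_{\text{inner Wick edges}}\phi(Q).
$$

*Proof.* Parametrise rung $i$ by $x_i,y_i$ as in (3.4). The cubes confine these variables to boxes, so we may insert cutoffs. Expand each localised dressed edge as a Fourier integral in its momentum, using Proposition 3.1(i).

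By (3.4), the phase of rung $i$ is $\theta_ix_i\cdot y_i$ plus affine terms, where $\theta_i$ is the difference of its two times. The rungs are now coupled only through the fixed value of $\sum_i\Delta_i$. So the sum is one value of a convolution of $\ell$ functions $W_i(\Delta)$ of the type in Lemma 2.1(c).

Pass to Fourier series. Bound two factors in $L^2$ by Lemma 2.1(c), and the others in $L^\infty$ by Lemma 2.1(b). Do this once with rungs $1,2$ and once with rungs $3,4$, and take the geometric mean. Since $3d/4\ge9/4$, the convolution is at most $C^\ell L^{(2\ell-1)d}\prod_i\omega(\theta_i)^{9/4}$. With the vertex factors $\Lambda^{-2\ell}$, this becomes
$$C^\ell L^{-d}\prod_iL^2\omega(\theta_i)^{9/4}.$$

Following the pointers from a middle rung, we must leave the removed part through one of its ends. So at least $\lfloor\ell/2\rfloor$ rungs contain vertices whose times are linearly ordered. Use one time from each rung, including these, together with the $\theta_i$ as variables. Lemma 2.1(a) bounds each $\theta_i$-integral by $C$, and the ordering gives the factorial. ∎

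### 5.2. Chains

Let $v_0,\dots,v_\ell$, with $\ell\ge4d$, be the merged links, listed from parent to child. Their times are $t_i$, and their *gaps* are $\theta_i=t_{i-1}-t_i\ge0$.

The double edge above $v_i$ carries $k_i+x$ upwards and $k_i$ downwards. The one below $v_\ell$ carries $k_{\ell+1}+x$ and $k_{\ell+1}$. The total phase is
$$
\sum_{i=0}^\ell t_i\,x\cdot(k_i-k_{i+1})=t_0\,x\cdot(k_0-k_{\ell+1})+(t_0-t_\ell)\,x\cdot k_{\ell+1}-\sum_{i=1}^\ell\theta_i\,x\cdot k_i .
$$
For fixed gaps, its dependence on $t_0$ is the phase of the merged vertex.

For $1\le i\le\ell$, the pointer of $v_i$ can be on either edge leading to $v_{i-1}$. The two choices have opposite signs in (3.1) and do not affect the rest of the diagram. Summing over them gives
$$
B(t,r;k)=G(t,r;\tfrac{k+x}L)F(r,t;\tfrac kL)-F(t,r;\tfrac{k+x}L)\bar G(t,r;\tfrac kL).
$$
Up to a constant factor of modulus at most one, the merged part thus contributes
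$$
\mathcal H(t_0)=\Lambda^{-\ell}\sum_{k_1,\dots,k_\ell}\ \prod_{i=0}^\ell\varsigma(x,k_i-k_{i+1})\prod_{i=1}^\ell\psi(t_i)\,e(-\theta_ix\cdot k_i)\,B(t_{i-1},t_i;k_i),
$$
defined for $\sum\theta_i\le t_0\le T$. It vanishes if $x=0$ and $k_0\ne k_{\ell+1}$.

**Lemma 5.2.** *For every $\epsilon>0$ and $L\ge L(\epsilon)$,*
$$
\int\big(\|\mathcal H\|_\infty+\|\partial_{t_0}\mathcal H\|_\infty\big)\,d\theta_1\cdots d\theta_\ell\le C_\epsilon\,\epsilon^\ell\,\kappa(x).
$$

*Proof.* If $x=0$, all $k_i$ coincide, and the left side is at most $(C/\Lambda)^\ell$.

Let $x\ne0$, and expand $\varsigma=1-\mathbb 1_{k_i=k_{i+1}}$. In each of the $2^{\ell+1}$ terms, the $k_i$ fall into groups of equal momenta. A group of $p$ factors tied to $k_0$ or $k_{\ell+1}$ contributes at most $(C/\Lambda)^p$. Any other group with $p\ge2$ contributes at most $C^pL^d\Lambda^{-p}\le(CL^{-1/2})^p$.

It remains to treat single factors. We have $B(r,r;k)=F(r,r;\frac kL)-F(r,r;\frac{k+x}L)$. By Proposition 3.1(i) and (2.1), a single factor is at most
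$$
C\Lambda^{-1}\min\big(1,|x|/L+\theta\big)\prod_a\mathcal P(\theta x^a). \tag{5.1}
$$
Its $t_0$-derivative obeys the same bound without the minimum.

With $g=|x|_\infty$ we have $\Lambda^{-1}\prod_a\mathcal P(\theta x^a)\le\mathcal P(g\theta)$. This function has mass at most $C/g$ on each period $1/g$. Treating $\theta\le1/(2g)$ separately, we see that the integral of (5.1) against $e^{-\Gamma\theta}$ is at most
$$
\frac Cg\Big(\frac gL+\frac1\Gamma\Big)+\frac Cg\sum_{l\ge1}e^{-\Gamma l/(2g)}\le C\Big(\frac1L+\frac1\Gamma\Big).
$$
Without the minimum, the integral over $[0,T]$ is at most $C$. The derivative falls on one factor at a time. Since $1\le e^{\Gamma T}\prod_ie^{-\Gamma\theta_i}$, a large $\Gamma$ proves the lemma for small $x$.

Suppose $x$ is not small. The Poisson kernel $\sum_le^{-|l|/L}e(l\beta)$ is comparable to $\mathcal P(\beta)$. So Lemma 2.2(a) gives
$$
\int_0^1\prod_a\mathcal P(\theta x^a)\,d\theta\le C\sum_{y:\ x\cdot y=0}e^{-|y|_1/L}\le C\eta\Lambda .
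$$
Every factor now contributes at most $C\eta$. As $\eta^{4d}=L^{-2}$ and $\ell\ge4d$, the claim follows. ∎

### 5.3. Integration over the times of the core

**Lemma 5.3.** *Consider a forest with $N$ vertices, in which $\hat v$ denotes the parent of $v$. Let the sets $\mathcal M_v\subset\mathbb Z$ have at most $CL^{3d}$ elements. There is a function $I(\mathbf m)$, with $\sum_{\mathbf m\in\prod\mathcal M_v}I(\mathbf m)\le(C\log^2L)^N$, such that*
$$
\Big|\int_{[0,T]^N}\prod_v\varphi_v(t_v)e(m_vt_v)\prod_{v\text{ with a parent}}\mathbb 1_{t_v\le t_{\hat v}-c_v}\,dt\Big|\le I(\mathbf m)
$$
*whenever $\|\varphi_v\|_{BV}\le1$ and $c_v\ge0$.*

*Proof.* Expand each indicator in a Fourier series in $t_{\hat v}-t_v$, with a fixed period larger than $2T$. Its coefficients are $O(\langle\sigma\rangle^{-1})$, as is the Fourier transform of $\varphi_v$. So we may take
$$
I(\mathbf m)=C^N\sum_{\boldsymbol\sigma}\prod_v\langle\sigma_v\rangle^{-1}\Big\langle m_v-\sigma_v+\sum_{\hat v'=v}\sigma_{v'}\Big\rangle^{-1},
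$$
where $\sigma_v=0$ if $v$ has no parent. Sum over $(m_v,\sigma_v)$, treating parents before children. Each sum is at most
$$\sup_{y\in\mathbb R}\sum_{m\in\mathcal M_v}C\langle m+y\rangle^{-1}\log(1+\langle m+y\rangle)\le C\log^2L.\qquad∎$$

### 5.4. Proof of Theorem 2.3

Group together the skeletons that differ only by the pointer choices summed in Section 5.2. Consider one group, whose core has $N$ vertices. Fix the cubes, the jumps, the momenta of the core, the times in removed rungs, and the gaps in merged parts.

By Proposition 3.1(ii), the remaining time integral is a superposition of integrals covered by Lemma 5.3. The functions $\mathcal H$ and the constraints involving fixed times are included in the $\varphi_v$. For fixed cubes, each $m_v$ takes at most $CL^{3d}$ values.

Now integrate over the fixed times and gaps by Lemmas 5.1 and 5.2. Sum over the momenta of the core by Theorem 4.1, applied to each component, and then over $\mathbf m$. Each jump takes at most $CL^d$ values, which the factor $L^{-d}$ of Lemma 5.1 compensates.

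Finally, sum over the cubes. Each Wick edge carries the summable weight $\phi(Q)$, and a source has boundedly many cubes. Given the cubes on the three other edges of a vertex, its pointer edge has boundedly many cubes, by conservation.

Altogether the group contributes at most
$$
C(\log L)^{CN}L^{-c\max(N-C,0)}\prod_{\text{shortened ladders}}\frac{C^\ell}{\lfloor\ell/2\rfloor!}\prod_{\text{merged parts}}C_\epsilon(C\epsilon)^\ell . \tag{5.2}
$$
In case (I) the power of $L$ is $L^{-cN}$.

Each removed or merged part of length $\ell$ has at most $C^\ell$ labellings, and there are at most $N$ such parts. Fix $\epsilon$ small. The sums over all lengths and labellings then contribute $C^N$. There are at most $C(N+2)^{CN}$ cores with $N$ vertices.

Let $\Phi$ be the sum over skeletons with at most $4M$ vertices. It is holomorphic in the $\zeta_i\in\mathbb D$. Since $N\le4M=O(\log L)$, the bound (5.2) gives $|\Phi|\le L$ for large $L$. In case (I), the skeletons with at least one vertex contribute $O(L^{-c})$, and the remaining one is $F^{\rho\rho'}$.

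Each vertex factor vanishes at $\zeta_i=0$. So the Taylor coefficients of $\Phi$ of degree at most $M$ in each variable coincide with those of the series (I)–(III). Cauchy's inequalities give the two moment bounds.

In case (I) they also give
$$\mathbb E\,b_k(t)\bar b_k(t')=\Phi(\zeta_0,\zeta_0)+O(L\zeta_0^M).$$
Proposition 3.1(iii) completes the proof. ∎

## 6. Proof of Theorem 1.1

Put $\|a\|=\sum_ke^{|k|/L^2}|a_k|$. Then $\|\mathcal N_t(a,b,c)\|\le\|a\|\|b\|\|c\|$, and the same holds in $\ell^1$.

For $n\le M$ and large $L$, the vector $a_n$ is supported in $|k|\le L^2$. Also $J^\pm_{n,kk'}=0$ unless $|k\mp k'|\le L^2$. Let $\Pi$ be the projection onto $|k|\le L^{20d}$. Below, $C_0$ denotes sufficiently large constants depending on $d$ but not on $K$.

By Theorem 2.3 and Markov's inequality, there is an event $\Omega_L$ of probability at least $1-L^{-2}$ on which, for all $n\le M$,
$$
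\int_0^T\|a_n\|^3dt\le L^{8d},\qquad \iint_{r\le t}\|J_n(t,r)\Pi\|\,dr\,dt\le L^{C_0}.
$$
On this event the recursive equations for $a_n$ and $J_n$ give
$$
\sup_t\|a_n\|\le L^{9d},\qquad \int_0^T\sup_t\|J_n(t,r)\Pi\|\,dr\le L^{C_0}.
$$

We work in $C([0,T])$ with the norm $\sup_t\|\cdot\|$. Define
$$
\mathcal Jh(t)=\sum_{n\le M}\zeta_0^n\int_0^tJ_n(t,r)\Pi h(r)\,dr .
$$
The formal equations hold through order $M$, and $\psi(t,\zeta_0)=1$. Therefore
$$
\dot b=i\mathcal N_t(b,b,b)+\mathsf d,\qquad \partial_t\mathcal Jh=\Pi h+i\mathcal B_t(b)\mathcal Jh+\mathcal Eh,
$$
where $\|\mathcal J\|\le L^{C_0}$ and $\|\mathsf d\|+\|\mathcal E\|\le L^{C_0}\zeta_0^M$. Choose $K$ so that $\zeta_0^M\le L^{-10C_0}$.

Let $\mathcal Z(v)$ be the part of $i\mathcal N_t(b+v,b+v,b+v)$ that is quadratic or cubic in $v$. The map
$$
h\mapsto-\mathsf d-\mathcal Eh+\mathcal Z(\mathcal Jh)
$$
is a contraction of the ball of radius $L^{-8C_0}$. For its fixed point, $\tilde a=b+\mathcal Jh$ has the correct initial value and satisfies
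$$
\partial_t\tilde a-i\mathcal N_t(\tilde a,\tilde a,\tilde a)=(\Pi-1)h .
$$
Because of the exponential weight, the right side has $\ell^1$ norm at most $\exp(-L^{20d-2})$. Also $\|\tilde a\|_{\ell^1}\le CL^{9d}$. By Gronwall's inequality and continuation in $\ell^1$, the exact solution exists on $[0,T]$, and
$$
\|a-\tilde a\|_{\ell^1}\le C\exp\big(CL^{18d}-L^{20d-2}\big).
$$
Hence $\|a-b\|_{\ell^1}\le L^{-1}$ on $\Omega_L$. The function $u$ stays bounded and has smooth data, so it is smooth.

Finally, Theorem 2.3 gives $\|b_k(t)\|_{L^4}\le CL^{1/4}$. So replacing $\mathbb 1_{\Omega_L}a_k\bar a_k$ by $b_k\bar b_k$ changes the expectation by $O(L^{-1/2})$. The last assertion of Theorem 2.3 concludes the proof. ∎

## 7. Addenda

### 7.1. Proof of Lemma 2.1

(a) The lattice $\{(l,\theta l-m):l,m\in\mathbb Z\}$ has covolume one. It has $L\omega$ points in the rectangle $[-L,L]\times[-1/L,1/L]$, whose area is $4$. If these points are not collinear, triangulating their convex hull shows that $L\omega\le10$.

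Otherwise they are consecutive multiples of one vector $(q,q\theta-m)$, with $1\le q\le C/\omega$ and $|q\theta-m|\le C/(\omega L^2)$. Summing over $q$ gives the measure bound, which is trivial for $\epsilon\le10/L$.

(b) Let $l$ range over an interval of length $CL$. By taking differences, any arc of length $1/L$ contains $\theta l$ for at most $CL\omega$ values of $l$. Hence
$$\sum_l\mathcal P(\theta l+\beta)\le CL^2\omega$$
for every $\beta$. If $\mathsf c=1$, apply (2.1) in $y$ and then sum over $x$. The terms with $\mathsf c\ne1$ contribute $O(L^d)$, and $L^d\le L^{2d}\omega^d$.

(c) For $x=\Delta$ use the same bounds together with $\mathcal P\le L$. For $x+y=\Delta$, the phase in $x$ is $-\theta|x|^2$ plus affine terms. Squaring and differencing gives
$$|W(\Delta)|^2\le C\sum_{|l|\le CL}\prod_a\mathcal P(2\theta l^a)\le CL^{2d}\omega^d,$$
and there are $O(L^d)$ values of $\Delta$. In both cases, the terms with $\mathsf c\ne1$ have $\ell^2_\Delta$ norm $O(L^d)$, which is acceptable. ∎

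### 7.2. Proof of Lemma 2.2

(a) The lattice $x^\perp\cap\mathbb Z^d$ has covolume $|x|/\gcd(x)$, and its successive minima are at least $1$. By Minkowski's second theorem, any translate of it has at most $C(\Lambda\gcd(x)/|x|+L^{d-2})$ points in a box.

For a sphere, fix $d-2$ coordinates. By Jarník's theorem [Ja], a strictly convex arc of length $O(L)$ contains $O(L^{2/3})$ lattice points. This gives $C\Lambda L^{-1/3}\le\eta A$.

(b) Small vectors lie on $O(L^{1/2})$ lines, so the sum is $O(L^{3/2}+L^{d-2})$.

(c) Integrate $We(-m\theta)$ over $\theta\in[0,1]$, with $\mathsf c=1$, $\lambda=\lambda'=0$ and non-negative cutoffs. Then use Lemma 2.1(a),(b). ∎

### 7.3. Proof of Proposition 3.1

*Stability.* Localise $f_1,f_2,f_3$ to cubes and expand them in Fourier integrals. Lemma 2.1(b) gives
$$
\|\mathcal Q_\theta(f_1,f_2,f_3)\|_Q\le CL^2\omega(\theta)^d\sum_{|Q_1+Q_2-Q_3-Q|\le C}\ \prod_i\|f_i\|_{Q_i}. \tag{7.1}
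$$
The factor $L^2\omega^d$ has bounded integral over $[-T,T]$. The operator $\mathcal R_\beta$ obeys (7.1) with $\langle\beta\rangle^{-d}$ in place of this factor. Also $\sum_{|\theta|\le T}q_\theta^{-d}<\infty$, because $d\ge3$.

Write either system as $Y=\mathcal V(Y)$, with $Y=(G,F)$. It suffices to consider two couplings, both bounded by $2$. On bounded sets, the differences $\delta Y$ and $\delta\mathcal V$ satisfy
$$
\|\delta\mathcal V_G\|_t\le C\int_0^t\|\delta Y\|_\tau\,d\tau,\qquad \|\delta\mathcal V_F\|_t\le C\|\delta G\|_t+C\int_0^t\|\delta Y\|_\tau\,d\tau .
$$
So for large $\Gamma$, the map $\mathcal V$ is contracting in the norm $\sup_te^{-\Gamma t}(\|G\|_t+\Gamma^{-1/2}\|F\|_t)$.

This gives uniqueness and local existence for (1.3)–(1.4). It also shows that a bounded approximate solution with a sufficiently small defect $\epsilon$ lies within $C\epsilon$ of an exact solution. The constants do not depend on $L$ or $\Gamma_0$.

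*Regularity.* Every bounded solution satisfies (i). For the derivative of $G$ in its first time, differentiate (3.2) and use (7.1). For the second time, apply Gronwall's inequality to (3.2). Then differentiate (3.3). The same argument shows that the solution of (1.3)–(1.4) is Lipschitz in time.

Property (ii) is read off from (3.2)–(3.3). Indeed, $\mathbb 1_{r\le t}G(t,r)$ has bounded variation in each variable separately, and $\Sigma$ and $D$ are integrable by (7.1).

*Approximate solutions.* Given $\tau_1,\tau_2\in[0,T]$, stop the solution of (1.3)–(1.4). That is, take
$$G(t\wedge\tau_i,r\wedge\tau_i),\qquad F(t\wedge\tau_i,t'\wedge\tau_j).$$
We claim that these functions solve (3.2)–(3.3), with couplings $\mathbb 1_{[0,\tau_i]}$, up to a defect $o(1)$ that is uniform in $\tau_1,\tau_2$.

Put $\theta=\tau-\tau'$. Consider the arcs $\theta=\theta_0+\beta L^{-2}$ with $\theta_0\in\mathbb Q$, $q_{\theta_0}\le H$ and $|\beta|\le H$. By Lemma 2.1(a) and (7.1), their complement contributes $O(H^{2-d})$. The corresponding tails of (1.3)–(1.4) also vanish as $H\to\infty$.

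On an arc, Lipschitz continuity lets us replace $\theta$ by $\theta_0$ in the time arguments and in the limits of integration. In (3.2), the restriction $\beta\ge0$ remains when $\theta_0=0$.

For $f_i\in C_c^\infty$, split $x,y$ into residue classes modulo $q=q_{\theta_0}$. We have $\sum_{x,y\bmod q}e(\theta_0x\cdot y)=q^d$. Passing from Riemann sums to integrals gives
$$
L^{-2}\mathcal Q_{\theta_0+\beta L^{-2}}(f_1,f_2,f_3)\to q^{-d}\mathcal R_\beta(f_1,f_2,f_3),
$$
with all derivatives in $s$. By density and (7.1), the convergence holds in each $\|\cdot\|_Q$ for the functions at hand, uniformly in time. In (3.3), the sum over $Q$ is controlled by dominated convergence.

In (3.2) we need uniformity as $|Q|\to\infty$. Two of the three arguments of $\Sigma$ are correlations, so up to a small error their cubes lie in a fixed ball. Then $x$ or $y$, say $y$, has a coordinate $y^a$ of size at least $c|Q|L$ throughout its box.

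Sum over $x$ first, and estimate the other coordinates trivially. This replaces $L^2\omega^d$ in (7.1) by
$$C\sum_{y^a}\mathcal P(\theta y^a+\lambda)+CL^{2-d},$$
where $\lambda$ depends on the Fourier variables but not on $\theta$. The integral of this expression over the arc is at most $C(|Q|^{-1}+H/L)$. Letting $L\to\infty$ gives the bound $C|Q|^{-1}$ for the limiting term. The claim follows.

*Conclusion.* Changing the couplings by $\epsilon$ in $L^1(0,T)$ changes the defect by $O(\epsilon)$. Choose $\Gamma_0$ large and then $\mathcal U$ thin. For large $L$ and all $\mu_1,\mu_2\in\mathcal U$, the system with couplings $\varrho(\cdot,\mu_i)$ then has a uniformly bounded solution.

Locally this solution is a uniform limit of holomorphic iterates, so by uniqueness it is holomorphic. Its Taylor series at zero is the formal solution, because the equations determine the coefficients recursively.

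For $\mu_1=\mu_2=1$ the couplings equal $1$, and the defect of the limiting solution tends to zero. This proves (iii). ∎

## References

[Bo] A. Bouchet, Unimodularity and circle graphs, *Discrete Math.* 66 (1987).

[CG] C. Collot, P. Germain, On the derivation of the homogeneous kinetic wave equation, *Comm. Pure Appl. Math.* 78 (2025).

[DELRV] S. Dartois, O. Evnin, L. Lionni, V. Rivasseau, G. Valette, Melonic turbulence, arXiv:1810.01848.

[DH0] Y. Deng, Z. Hani, On the derivation of the wave kinetic equation for NLS, *Forum Math. Pi* 9 (2021).

[DH1] Y. Deng, Z. Hani, Full derivation of the wave kinetic equation, *Invent. Math.* 233 (2023).

[DH2] Y. Deng, Z. Hani, Derivation of the wave kinetic equation: full range of scaling laws, arXiv:2301.07063.

[DH3] Y. Deng, Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.

[DNY] Y. Deng, A. Nahmod, H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, *Invent. Math.* 228 (2022).

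[dS] A.-S. de Suzzoni, Singularities in the weak turbulence regime for the quintic Schrödinger equation, *Doc. Math.* 27 (2022).

[DK] A. Dymov, S. Kuksin, Formal expansions in stochastic model for wave turbulence 2: method of diagram decomposition, arXiv, 2019.

[DKMV] A. Dymov, S. Kuksin, A. Maiocchi, S. Vlăduţ, The large-period limit for equations of discrete turbulence, arXiv:2104.11967.

[Ja] V. Jarník, Über die Gitterpunkte auf konvexen Kurven, *Math. Z.* 24 (1926).

[Kr] R. H. Kraichnan, The structure of isotropic turbulence at very high Reynolds numbers, *J. Fluid Mech.* 5 (1959).

[LS] J. Lukkarinen, H. Spohn, Weakly nonlinear Schrödinger equation with random initial data, *Invent. Math.* 183 (2011).

[Za] S. Zahedi, Discrete wave turbulence for a coupled system of quintic Schrödinger equations, arXiv:2603.02393.
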